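\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\eps{\varepsilon}
\newcommand\bbP{\mathbb P}
\newcommand\bbC{\mathbb C}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\calo{\mathcal O}
\newcommand\calc{\mathcal C}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Pic{Pic}

\begin{document}

\title{The optimal bound for Seshadri fibrations of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

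\begin{abstract}
We show that if the Seshadri constant of an ample line bundle $L$ at a very
general point of a smooth threefold is less than $\sqrt[3]{L^3/5}$, then it is
computed on the fibers of a rational fibration. The constant $5$ is optimal, and
the quintic del Pezzo threefold is the only threefold which attains the bound
and has no such fibration.
\end{abstract}

%*****************************************************************************
\section{Introduction}

The Seshadri constant, defined by Demailly \cite{Dem92}, measures how positive an
ample line bundle $L$ is near a point. On a variety of dimension $n$ its value
$\eps(L;1)$ at a very general point is at most $\sqrt[n]{L^n}$. If it is much
smaller, then the variety carries a fibration whose fibers account for the
defect. This was discovered by Nakamaye \cite{Nak03} for surfaces and by Hwang
and Keum \cite{HwaKeu03} in all dimensions. It raises the problem of finding the
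exact point at which the fibration has to appear.

For surfaces the answer is known. The inequality $L^2>\frac43\eps(L;1)^2$ forces
a fibration \cite{HwaKeu03}, the cubic surface shows that $\frac43$ cannot be
lowered \cite{SzeTut04}, and Syzdek and Szemberg \cite{SyzSze10} proved that there
is no other extremal surface. As far as we know, the optimal constant has not
been determined in any higher dimension.

Here we solve the problem for threefolds. We prove in Theorem \ref{main} that
$$
   L^3>5\,\eps(L;1)^3
$$
forces a fibration, and that in the case of equality the only exception is the
del Pezzo threefold of degree $5$.

First we bound the volume of an arbitrary divisor in terms of a family of
possibly singular curves which is not contracted by any fibration (Theorem
\ref{volume}). The use of chains of curves and of differentiation in parameter
directions goes back to Ein, K\"uchle and Lazarsfeld \cite{EKL95}. The sharp
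constant comes from the Hodge Index Theorem, applied on a surface swept out by
curves of the family which meet a fixed one.

Then we apply this bound to Seshadri curves and study the case of equality. As a
by-product we obtain $\eps(L;1)\geq\min\{1,\sqrt[3]{L^3/5}\}$, which improves
the bound $\frac12$ of Nakamaye \cite{Nak05} and Cascini--Nakamaye
\cite{CasNak14}.

%*****************************************************************************
\section{Preliminaries and auxiliary lemmas}

We work over $\bbC$. Unless stated otherwise, $X$ is a smooth projective
threefold. A property holds at a \emph{very general} point if it holds outside a
countable union of proper closed subsets.

\begin{definition}
Let $L$ be an ample line bundle on a projective variety. Its \emph{Seshadri
constant} at a point $x$ is
$$
   \eps(L;x)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC},
$$
where $C$ runs over the integral curves through $x$. Its value at a very general
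point is denoted by $\eps(L;1)$.

A \emph{Seshadri fibration} of $(X,L)$ is a dominant rational map
$f:X\dashrightarrow Y$ with irreducible general fibers and $0<\dim Y<\dim X$, such
that the closure $F$ of the fiber through a very general point $x$ satisfies
$$
   \eps(L|_F;x)=\eps(L;1).
$$
\end{definition}

On a surface this definition describes a fibration by Seshadri curves, that is, by
curves attaining the infimum. On a threefold the fibers may be curves or surfaces.

\begin{definition}
A \emph{pointed family of multiplicity $m$} on $X$ is a flat family
$(Z_t)_{t\in T}$ of integral curves or of integral surfaces, over an irreducible
variety $T$, together with a finite \'etale map $t\mapsto x_t$ from $T$ onto an
open set $U\subset X$, such that $\mult_{x_t}Z_t=m\geq1$ for all $t$.

A pointed family of curves $(C_t,x_t)$ is \emph{connecting} if no non-constant
rational map on $X$ is constant along the general $C_t$. Given a pointed family
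of curves and an $\bbR$-divisor $D$, we put
$$
   w(D)=\frac{D\cdot C_t}{m}.
$$
As the curves $C_t$ dominate $X$, we have $w(D)\geq0$ if $D$ is effective or big.
\end{definition}

\begin{remark}\label{family}
By \cite[Proposition 5.1.9]{Laz04}, every subvariety $Z\ni x$ of dimension $k>0$
of a polarized projective variety satisfies
\begin{equation}\label{subvar}
   L^k\cdot Z\geq\eps(L;x)^k\mult_xZ,
\end{equation}
and equality holds for some $Z$. Suppose that $\eps(L;1)^3<L^3$. Then at a very
general point of $X$ equality holds for a curve or a surface. The Hilbert scheme
has countably many components, so one irreducible family of such pairs $(Z,x)$
dominates $X$. Cutting down and shrinking its base, we obtain a pointed family
with
$$
   L^k\cdot Z_t=\eps(L;1)^k\,m,\qquad k=\dim Z_t\in\{1,2\}.
$$
We call it a \emph{Seshadri family}. If a Seshadri family of curves is not
connecting, then the Stein factorization of a map contracting its members is a
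Seshadri fibration.
\end{remark}

In the next three lemmas $(C_t,x_t)_{t\in T}$ is a pointed family of curves of
multiplicity $m$, with total space $\calc\subset T\times X$. By generic
smoothness, for general $t$ the projection $\calc\to X$ is a submersion at a
general point of $C_t$. The first lemma is a form of the differentiation argument
of \cite[\S2]{EKL95}.

\begin{lemma}\label{diff}
For very general $t\in T$, every effective divisor $D$ on $X$ satisfies
$$
   \mult_{x_t}D\leq\mult_{C_t}D+w(D).
$$
\end{lemma}

\begin{proof}
The pairs $(t,D)$ are parametrized by countably many irreducible varieties, on
each of which $\mu=\mult_{x_t}D$ and $b=\mult_{C_t}D$ are constant, and each of
which is either smooth over $T$ or does not dominate $T$. So if $t_0$ is very
general, any $D$ extends to a holomorphic family $(D_t)_{t\in\Delta}$ with constant
$\mu$ and $b$, where $\Delta\subset T$ is a polydisc centered at $t_0=0$. Let
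$f(t,z)$ be the section of a line bundle on $\Delta\times X$ defining this family.

Let $y\in C_0$ be general. Near $(0,y)$ the variety $\calc$ is smooth, $f$ vanishes
along it to order $b$, and the initial form of $f$ at $(0,y)$ is a non-zero form of
degree $b$ on the normal space of $\calc$. As $\calc\to X$ is a submersion at this
point, $\Delta\times\{y\}$ is transversal to $\calc$. Hence $f(\cdot,y)$ has order
exactly $b$ at $0$.

Let $\varphi:\widetilde C\to X$ be the normalization of $C_0$. We have just seen
that the pull-back of $f$ to $\Delta\times\widetilde C$ has order exactly $b$ along
$\{0\}\times\widetilde C$. Therefore some derivative $\partial_t^\alpha f(0,\cdot)$
with $|\alpha|=b$ defines a non-zero global section of $\varphi^*\calo_X(D)$. On the
other hand $f$ vanishes to order $\mu$ along the graph of $t\mapsto x_t$, so in a
local trivialization this derivative has order at least $\mu-b$ at $x_0$. The
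section thus has at least $m(\mu-b)$ zeros, and $D\cdot C_0\geq m(\mu-b)$.
\end{proof}

We call an irreducible subvariety $Z\subsetneq X$ \emph{saturated} if it meets $U$
and contains $C_t$ whenever it contains $x_t$.

\begin{lemma}\label{saturated}
If the family is connecting, then a very general point of $X$ lies on no saturated
subvariety.
\end{lemma}

\begin{proof}
Being saturated is a constructible condition on the Hilbert scheme. So if the
assertion fails, there is an irreducible family $(Z_q)_{q\in Q}$ of saturated
subvarieties dominating $X$. Cutting down $Q$, we may assume that its total space
is finite and \'etale, of degree $r$ say, over a dense open set $X^0\subset X$. The
map
$$
   f:X^0\longrightarrow\Sym^rQ,\qquad f(x)=\{q\in Q:\ x\in Z_q\}
$$
is not constant. If $x_t\in X^0$, then $C_t\subset Z_q$ for all $q\in f(x_t)$. Hence
$f(y)\supset f(x_t)$ for $y\in C_t\cap X^0$, and both sets have $r$ elements. So $f$ is
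constant along $C_t$, a contradiction.
\end{proof}

\begin{lemma}\label{normal}
Let $t$ be general, let $\varphi:\widetilde C\to X$ be the normalization of $C_t$, and
let
$$
   \nu=2g(\widetilde C)-2-K_X\cdot C_t
$$
be the degree of the normal sheaf $N=\varphi^*T_X/T_{\widetilde C}$. Then $\nu\geq0$.
If $\nu=0$, then $N$ is trivial and $m=1$.
\end{lemma}

\begin{proof}
Near a general $t$ the curves can be normalized simultaneously, so there is a
Kodaira--Spencer map $T_tT\to H^0(N)$. Its image generates $N$ at a general point.
Hence $\nu\geq0$, and $\nu=0$ implies $N\cong\calo^{\oplus2}$. In that case the
kernels of the Kodaira--Spencer maps form a line field on an open subset of $T$.
Along its integral curves $C_t$ is constant, while $x_t$ moves. Since $C_t$ has only
finitely many singular points, $m=1$.
\end{proof}

The last lemma is local. It makes no assumption on the type of the singularity.

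\begin{lemma}\label{forms}
Let $C\subset X$ be an integral curve with multiplicity $m\geq2$ at $x$, and let
$d\geq e\geq1$ be integers. Let $W$ be the space of the degree $d$ parts of those germs
of functions at $x$ which vanish to order at least $d$ at $x$ and to order at least
$e$ along $C$. Then
$$
   \dim W\leq\frac{m}{m-1}\cdot\frac{(d-e)^2}2+2d+1 .
$$
\end{lemma}

\begin{proof}
We start with a general estimate. Let $V\neq0$ be a space of ternary forms of degree
$k$, and let $M$ be its moving part on a blow-up of $\bbP^2$ which resolves the base
points. Then
\begin{equation}\label{pick}
   \dim V\leq\tfrac12M^2+2k+1 .
\end{equation}
Indeed, if $M^2=0$, then a general line dominates the image of the map given by $V$.
So $V$ restricts injectively to that line and $\dim V\leq k+1$. If $M^2>0$, consider
the valuation given by a general line and a general point on it. Its values on $V$
are $\dim V$ lattice points in the triangle with vertices $(0,0)$, $(k,0)$, $(0,k)$.
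They lie in the Okounkov body of $M$, which has area $\frac12M^2$
\cite[Theorem A]{LazMus09}. If they are collinear, there are at most $k+1$ of them.
Otherwise their convex hull has area at most $\frac12M^2$ and perimeter at most
$4k$, and \eqref{pick} follows from Pick's formula.

Now assume $W\neq0$. Choose coordinates $z_1,z_2,z_3$ at $x$ such that the plane
$z_3=0$ contains no tangent direction of $C$. For small $c\neq0$ the plane $z_3=c$ meets
$C$ near $x$ in $m$ distinct points. Write them as $(cq,c)$ with
$q\in Q_c\subset\bbC^2$. As $c\to0$, the sets $Q_c$ tend to the finite set $Q_0$ of
tangent directions of $C$. If $f$ is a germ as in the statement, with degree $d$ part
$F$, then
$$
   f_c(q)=c^{-d}f(cq,c)
$$
has multiplicity at least $e$ at the points of $Q_c$ and tends to $F(q,1)$, uniformly
on compact sets.

Fix a large integer $l$. Let $V_c$ be the space of polynomials on $\bbC^2$ of degree at
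most $ml$ with multiplicity at least $l$ at the points of $Q_c$. Let $V$ be a limit of
the $V_c$ in a Grassmannian, along a sequence $c\to0$. We view it as a space of forms
of degree $ml$. Its elements vanish on $Q_0$, and
$$
   \dim V\geq\binom{ml+2}2-m\binom{l+1}2=\tfrac12(m^2-m)l^2+ml+1 .
$$
For every direction, $V_c$ contains the $l$-th power of the product of the $m$ lines
with that direction through the points of $Q_c$. Passing to the limit for two
different directions, we see that $V$ has no fixed curve.

Let $P$ and $M$ be the moving parts of $W$ and $V$ on a common resolution. General
elements $F\in W$ and $G\in V$ have no common factor. They are limits of functions
having multiplicities at least $e$ and $l$ at the $m$ points of $Q_c$. By conservation
of intersection numbers, their local intersection numbers at the points of $Q_0$ add
up to at least $mel$. General members of the two moving systems do not meet over
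$Q_0$, so B\'ezout's theorem gives
$$
   P\cdot M\leq ml(d-e).
$$
By \eqref{pick} we have $M^2\geq(m^2-m)l^2-2ml$. The Hodge Index Theorem yields
$$
   P^2\leq\frac{m^2l^2(d-e)^2}{(m^2-m)l^2-2ml}.
$$
Letting $l\to\infty$ we get $P^2\leq\frac m{m-1}(d-e)^2$. It remains to apply
\eqref{pick} to $W$.
\end{proof}

%*****************************************************************************
\section{Connecting families of curves and volumes}

We write $\vol(D)$ for the volume of a divisor, so that $\vol(D)=D^3$ if $D$ is ample.
Put
$$
   c_0=8-\frac{16}{3\sqrt3}=4.92\ldots
$$

\begin{theorem}\label{volume}
Let $(C_t,x_t)$ be a connecting pointed family of curves of multiplicity $m$ on a
smooth projective threefold $X$. Then every big divisor $D$ satisfies
$$
   \vol(D)\leq5\left(\frac{D\cdot C_t}m\right)^3 .
$$
The constant $5$ can be replaced by $c_0$, unless both of the following hold:
\begin{itemize}
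\item[a)] $m=1$ and a very general $C_t$ is a smooth rational curve with trivial
   normal bundle;
\item[b)] there is a surface $S\subset X$ with $S\cdot C_t=1$, such that
   $A^2\cdot S\leq5(A\cdot C_t)^2$ for all ample $\bbQ$-divisors $A$.
\end{itemize}
\end{theorem}

\begin{proof}
In Step 1 we construct a surface $S$ from chains of two curves. In Steps 2 and 3 we
bound volumes on $S$ and deduce a bound on $X$. Steps 4 and 5 evaluate this bound.
They leave one case, which is settled in Step 6 by counting jets.

\medskip\noindent
\emph{Step 1. The surface $S$.}
Fix a very general $t$ and write $C=C_t$, $x=x_t$. By Lemma \ref{saturated}, no
subvariety through $x$ is saturated. In particular there is a point $t'\in T$ with
$x_{t'}\in C$ and $C_{t'}\neq C$. Let $B$ be an irreducible component, containing $t'$,
of the preimage of $C\cap U$ in $T$. It is a curve mapping onto $C\cap U$. The curves
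$C_u$ with $u\in B$ are not all equal, since otherwise $C_{t'}$ would contain $C$. So
they sweep out an irreducible surface $S\supset C$, which we take with its reduced
structure. Put
$$
   a=w(S),\qquad b=\mult_CS,\qquad \mu=\mult_xS .
$$
The parameters excluded in Lemma \ref{diff} map into a countable union of proper
closed subsets of $U$, and we may assume that $x$ lies on none of these. Then Lemma
\ref{diff} applies to $t$ and to all but countably many $u\in B$. We claim that
\begin{equation}\label{basic}
   a\geq1,\qquad b\leq a+1,\qquad \mu\leq a+b .
\end{equation}
As $S$ is not saturated, some curve of the family has its marked point on $S$ and is
not contained in $S$. This gives $S\cdot C\geq m$, which is the first inequality. For very
general $u\in B$ we have $\mult_{x_u}S\geq b$ and $\mult_{C_u}S=1$, so the second one is
Lemma \ref{diff} at $u$. The third one is Lemma \ref{diff} at $t$.

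It follows from \eqref{basic} that
$$
   \rho:=\frac ba\leq1+\frac1a\leq2 .
$$

\medskip\noindent
\emph{Step 2. Volumes on $S$.}
Let $X'\to X$ be a sequence of blow-ups of points $p_1,\dots,p_r$, lying on the
successive strict transforms of $C$, such that the last strict transform $C'$ is
smooth. We allow $r=0$ if $C$ is smooth. Let $m_j$ and $\mu_j$ be the multiplicities at
$p_j$ of the strict transforms of $C$ and $S$, and let $E_j\subset X'$ be the total
transform of the $j$-th exceptional divisor. Let $\widehat X\to X'$ be the blow-up of
$C'$, with exceptional divisor $G$. Omitting pull-backs from the notation, the strict
transform of $S$ is
$$
   \widehat S=S-\sum\mu_jE_j-bG .
$$
Let $Y\to\widehat S$ be a resolution of singularities. Choose real numbers $\tau_j\geq0$
and let $Z$ be the pull-back to $Y$ of $G+\sum\tau_jE_j$. This is an effective
$\bbR$-divisor whose support maps into $C$.

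For divisors $D_1,D_2$ on $X'$ we have $G\cdot D_1\cdot D_2=0$ and
$G^2\cdot D_1=-D_1\cdot C'$. Moreover $E_j^3=1$, $E_i\cdot E_j\equiv0$ for $i\neq j$,
$E_j\cdot C'=m_j$ and
$$
   -G^3=\deg N_{C'/X'}=\nu-2\sum m_j,
$$
with $\nu$ as in Lemma \ref{normal}. Hence $D\cdot Z=b\,(D\cdot C)$ for every divisor $D$
on $X$, and
$$
   Z^2=-\Big(ma-\sum\mu_jm_j\Big)+b\Big(\nu-2\sum m_j\Big)
       +2b\sum\tau_jm_j-\sum\tau_j^2\mu_j .
$$
We write this as $Z^2=-\kappa$, where
\begin{equation}\label{kappa}
   \kappa=ma-b\nu-\sum\gamma_j,\qquad
   \gamma_j=\mu_j(m_j-\tau_j^2)+2bm_j(\tau_j-1).
\end{equation}
We claim that every $\bbQ$-divisor $D$ on $X$ with $w(D)\geq0$ satisfies
\begin{equation}\label{onS}
   \vol(D|_S)\leq\Lambda\cdot w(D)^2,\qquad\mbox{where}\quad
   \Lambda=\max_{0\leq s\leq1}\left(2bms+\kappa s^2\right).
\end{equation}

We may assume that the pull-back of $D$ to $Y$ is big. Let $P+N$ be its Zariski
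decomposition, so that $\vol(D|_S)=P^2$. Every component $\Gamma$ of $Z$ maps to a point
or onto $C$, so $D\cdot\Gamma\geq0$. If $\Gamma$ is a component of $N$, then
$P\cdot\Gamma=0$, and otherwise $N\cdot\Gamma\geq0$. In both cases
$P\cdot\Gamma\leq D\cdot\Gamma$. Thus
$$
   P\cdot Z\leq D\cdot Z=bm\,w(D).
$$
Let $F\subset Y$ be the strict transform of $C_u$ for a very general $u\in B$. Since $Y$
contains only countably many negative curves, $F$ is nef. Therefore
$$
   0\leq P\cdot F\leq D\cdot F=m\,w(D).
$$
The curve $C_u$ has multiplicity $m$ at the general point $x_u$ of $C$, so
$Z\cdot F\geq G\cdot F\geq m$. Hence the number $\sigma=(P\cdot F)/(Z\cdot F)$ lies in
$[0,w(D)]$. As $(P-\sigma Z)\cdot F=0$ and $F$ is nef and numerically non-trivial, the
Hodge Index Theorem gives $(P-\sigma Z)^2\leq0$. So
$$
   P^2\leq2\sigma\,P\cdot Z-\sigma^2Z^2\leq2bm\,w(D)\,\sigma+\kappa\sigma^2,
$$
which proves \eqref{onS}.

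\medskip\noindent
\emph{Step 3. Volumes on $X$.}
Let $D$ be big and let $h(s)=\vol(D-sS)$ for $s\geq0$. This function is continuous and
non-increasing, and it vanishes for $s\geq w(D)/a$. By
\cite[Theorem A and Corollary C]{BFJ09}, it is continuously differentiable as long as
$D-sS$ is big, and for rational $s$ in this range $-\frac13h'(s)$ is the restricted
volume of $D-sS$ along $S$. The restricted volume is at most $\vol((D-sS)|_S)$. So
\eqref{onS} gives $-h'(s)\leq3\Lambda(w(D)-sa)^2$, and by integration
\begin{equation}\label{onX}
   \vol(D)\leq\frac\Lambda a\cdot w(D)^3 .
\end{equation}

It remains to choose the blow-ups and the numbers $\tau_j$. Unless another value is
specified, we take $\tau_j=1$, which gives $\gamma_j=\mu_j(m_j-1)\geq0$.

\medskip\noindent
\emph{Step 4. The case $m=1$.}
Here $\kappa\leq a$, so
$$
   \frac\Lambda a\leq2\rho+1\leq5 .
$$
This proves the inequality of the theorem. The number $a$ is now an integer. If
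$(a,b)\neq(1,2)$, then $\rho\leq\frac32$ and $\Lambda/a\leq4$. So let $a=1$ and $b=2$.

If $\nu\geq1$, or if $C$ is singular, then \eqref{kappa} gives $\kappa\leq-1$, since
$\mu_j\geq b=2$. Then $\Lambda\leq3$. We may thus assume that $C$ is smooth and, by Lemma
\ref{normal}, that $N_{C/X}$ is trivial.

Suppose that $S$ has multiplicity $\mu_1\geq3$ at some point $p_1\in C$. We blow up this
point and take $\tau_1=\frac23$. Then $\gamma_1=\frac59\mu_1-\frac43\geq\frac13$, so
$\kappa\leq\frac23$ and $\Lambda\leq\frac{14}3<c_0$.

Otherwise $S$ has multiplicity exactly $2$ at every point of $C$. Then the quadratic
part of its equation is a nowhere vanishing section of
$$
   \Sym^2N_{C/X}^*\otimes\calo_C(S)\cong\calo_C(S)^{\oplus3}.
$$
So $\calo_C(S)$ is globally generated of degree $1$, and $C\cong\bbP^1$. (A pencil of
degree one is used in a similar way in \cite{SyzSze10}.) Thus a) holds, and b) follows
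from \eqref{onS} with $\Lambda\leq5$.

\medskip\noindent
\emph{Step 5. The cases $m=2$, $m=3$, and $m\geq4$ with $\mu>2a$.}
Now $\nu\geq1$ by Lemma \ref{normal}. We take $p_1=x$, so that $m_1=m$ and $\mu_1=\mu$.

For $m=2$ and $m=3$ we take $\tau_1=\sqrt m$. Then $\gamma_1=2bm(\sqrt m-1)$. If $m=2$, we
get $\kappa\leq2a-(4\sqrt2-3)b\leq2a-2.6\,b$. Using $\rho\leq2$ we find
$$
   \frac\Lambda a\leq\max_{0\leq s\leq1}\left(\rho\,(4s-2.6\,s^2)+2s^2\right)
   \leq\max_{0\leq s\leq1}\left(8s-3.2\,s^2\right)=4.8<c_0 .
$$
If $m=3$, we get $\kappa\leq3a-(6\sqrt3-5)b\leq3a-5.3\,b$, and
$$
   \frac\Lambda a\leq\max_{0\leq s\leq1}\left(\rho\,(6s-5.3\,s^2)+3s^2\right)
   \leq\max_{0\leq s\leq1}\left(12s-7.6\,s^2\right)=\frac{90}{19}<c_0 .
$$

Let $m\geq4$ and $\mu>2a$. By \eqref{basic} we have $\rho>1$. We take $\tau_1=\frac m2$.
Then $m-\tau_1^2\leq0$, so the bound $\mu\leq a+b$ gives
$$
   \gamma_1\geq(a+b)\Big(m-\frac{m^2}4\Big)+bm(m-2).
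$$
Consequently
$$
   \kappa\leq\frac{m^2}4\,a-\Big(\frac34m^2-m+1\Big)b
   \leq-m^2a\Big(\frac9{16}\rho-\frac14\Big).
$$
Substituting $v=ms$ in the definition of $\Lambda$, we obtain
$$
   \frac\Lambda a\leq\max_{v\geq0}\Big(2\rho v-\Big(\frac9{16}\rho-\frac14\Big)v^2\Big)
   =\frac{16\rho^2}{9\rho-4}\leq\frac{32}7<c_0 ,
$$
because $(7\rho-4)(\rho-2)\leq0$ for $1<\rho\leq2$.

\medskip\noindent
\emph{Step 6. The case $m\geq4$ with $\mu\leq2a$.}
We first show that every effective divisor $R$ satisfies
\begin{equation}\label{two}
   \mult_xR\leq2w(R).
\end{equation}
We may assume that $R$ is prime. For $R=S$ this is our assumption. If $R\neq S$, then $R$
does not contain $C_u$ for general $u\in B$, so $R\cdot C_u\geq m\cdot\mult_CR$. Hence
$\mult_CR\leq w(R)$, and \eqref{two} follows from Lemma \ref{diff}.

Now we count jets at $x$, as in \cite{Nak05}. Let $D$ be big, let $w=w(D)$, and let $n$ be
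a large multiple of $m$. Filter $H^0(X,nD)$ by the order of vanishing at $x$. The graded
piece of degree $d$ has dimension at most $\binom{d+2}2$, and by \eqref{two} it is zero
for $d>2nw$. For $d>nw$, a section of order at least $d$ at $x$ vanishes to order at least
$d-nw$ along $C$, by Lemma \ref{diff}. Since $\frac m{m-1}\leq\frac43$, Lemma \ref{forms}
shows that the graded piece then has dimension at most $\frac23n^2w^2+2d+1$. We use the
first bound for $d\leq\frac2{\sqrt3}nw$ and the second one for larger $d$. Summing up,
$$
   \vol(D)\leq6w^3\int_0^2\min\Big\{\frac{v^2}2,\frac23\Big\}\,dv=c_0w^3 .
$$
This completes the proof.
\end{proof}

%*****************************************************************************
\section{Seshadri constants of threefolds and fibrations}

Theorem \ref{volume} takes care of Seshadri families of curves. Families of surfaces can
be treated like curves on a surface, by the argument of Ein--Lazarsfeld
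\cite{EinLaz93} and Xu \cite{Xu95}.

\begin{lemma}\label{surfaces}
Let $L$ be an ample line bundle on $X$. If $(X,L)$ has a Seshadri family of surfaces and
no Seshadri fibration, then $L^3\leq2\,\eps(L;1)^3$.
\end{lemma}

\begin{proof}
Let $\eps=\eps(L;1)$, and let $(Z,x)$ be a very general member of the family. We have
$L^2\cdot Z=\eps^2m$, so the Hodge Index Theorem gives
\begin{equation}\label{hodge}
   L^3\cdot(L\cdot Z^2)\leq\eps^4m^2 .
\end{equation}

Let $m\geq2$. The surfaces dominate $X$, so the derivative of their equation in a suitable
parameter direction is a non-zero section of $\calo_Z(Z)$. Near $x$ it is the restriction
of a function of order at least $m-1$. Its zero scheme therefore defines an effective
$1$-cycle of class $Z^2$ with multiplicity at least $m(m-1)$ at $x$. Thus
$L\cdot Z^2\geq\eps\,m(m-1)$, and \eqref{hodge} gives
$L^3\leq\frac m{m-1}\eps^3\leq2\eps^3$.

Let $m=1$. Choose an irreducible curve in the Hilbert scheme parametrizing members of the
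family. These surfaces dominate $X$. If only one of them passed through a general point,
they would be the fibers of a rational map. By \eqref{subvar}, applied on the fibers,
this map would be a Seshadri fibration. Hence two of them pass through a very general
point, and their intersection contains a curve through that point. So
$L\cdot Z^2\geq\eps$, and \eqref{hodge} gives $L^3\leq\eps^3$.
\end{proof}

Let $V_5\subset\bbP^6$ be the quintic del Pezzo threefold, that is, a smooth section of the
Grassmannian $G(2,5)\subset\bbP^9$ by three hyperplanes. We can now prove the main result.

\begin{theorem}\label{main}
Let $X$ be a smooth projective threefold and $L$ an ample line bundle on $X$ with
$$
   \eps(L;1)\leq\sqrt[3]{\frac{L^3}5}.
$$
Then
\begin{itemize}
\item[a)] either $(X,L)$ has a Seshadri fibration,
\item[b)] or equality holds, $X\cong V_5$ and $L$ is a multiple of the hyperplane bundle.
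\end{itemize}
\end{theorem}

\begin{proof}
Let $\eps=\eps(L;1)$ and assume that there is no Seshadri fibration. By Remark
\ref{family} there is a Seshadri family. By Lemma \ref{surfaces} it consists of curves,
and by Remark \ref{family} it is connecting. Since $w(L)=\eps$, Theorem \ref{volume} gives
$L^3\leq5\eps^3$. So $L^3=5\eps^3$.

As $c_0<5$, conditions a) and b) of Theorem \ref{volume} hold. Thus $m=1$, a very general
member $C$ of the family is a smooth rational curve with $K_X\cdot C=-2$, and we have a
surface $S$ with $S\cdot C=1$.

The function $D\mapsto5(D\cdot C)^3-D^3$ is non-negative on the ample cone and vanishes at
$L$. So its differential at $L$ is zero, which means that
\begin{equation}\label{critical}
   L^2\cdot D=5\eps^2\,(D\cdot C)\qquad\mbox{for every divisor }D.
\end{equation}
In particular $L^2\cdot S=5\eps^2$. For small rational $s>0$ the divisor $L-sS$ is ample,
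so
$$
   (L-sS)^2\cdot S\leq5(\eps-s)^2 .
$$
The two sides agree at $s=0$. Comparing the linear terms we get $L\cdot S^2\geq5\eps$.
Therefore
$$
   (L-\eps S)\cdot L^2=0\qquad\mbox{and}\qquad(L-\eps S)^2\cdot L\geq0 .
$$
By the Hodge Index Theorem, $L$ is numerically equivalent to $\eps S$. So $S$ is an ample
divisor with $S^3=5$, and \eqref{critical} gives
$$
   (K_X+2S)\cdot S^2=5\,(K_X+2S)\cdot C=0 .
$$
Hence $(X,S)$ has sectional genus one.

A polarized manifold of sectional genus one is a del Pezzo manifold or a scroll over an
elliptic curve \cite[(12.3)]{Fuj90}. In the second case the projection would contract the
rational curves $C_t$, which is impossible for a connecting family. So $(X,S)$ is a del
Pezzo threefold of degree $5$. By \cite[(8.11)]{Fuj90} it is $V_5$ with its hyperplane
bundle. This bundle generates $\Pic V_5$, so $L$ is a multiple of it.
\end{proof}

Case b) is a true exception, so the constant $5$ cannot be lowered.

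\begin{example}
Let $H$ be the hyperplane bundle of $V_5$. We have $H^3=5$ and $\Pic V_5=\bbZ H$. The lines
on $V_5$ cover it and are parametrized by $\bbP^2$, see \cite{IskPro99}. As $H$ is very
ample, it follows that
$$
   \eps(H;1)=1=\sqrt[3]{H^3/5}.
$$
Suppose that $f:V_5\dashrightarrow Y$ is a Seshadri fibration, with $Y$ projective, and let
$F$ be the closure of the fiber through a very general point $x$. Then $F$ contains a line
$\ell$ through $x$. Indeed, otherwise the projection from $x$ would be finite on the blow-up
of $F$ at $x$, which would give $\eps(H|_F;x)>1$.

The lines in a proper closed subset of $\bbP^2$ sweep out at most a surface, so $\ell$ is a
general line of $V_5$. It therefore misses the indeterminacy locus of $f$, which has
codimension at least two \cite[Proposition II.3.7]{Kol96}. The pull-back of a general very
ample divisor on $Y$ is then a non-zero effective divisor disjoint from $\ell$. This
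contradicts $\Pic V_5=\bbZ H$.
\end{example}

Finally we relate Theorem \ref{main} to the following conjecture, see
\cite[Conjecture 5.2.4]{Laz04}. It is known for surfaces \cite{EinLaz93}.

\begin{conjecture}[Ein--Lazarsfeld]
An ample line bundle $L$ on a smooth projective variety satisfies $\eps(L;1)\geq1$.
\end{conjecture}

\begin{corollary}
An ample line bundle $L$ on a smooth projective threefold satisfies
$$
   \eps(L;1)\geq\min\Big\{1,\sqrt[3]{L^3/5}\Big\}.
$$
In particular the conjecture holds for threefolds with $L^3\geq5$.
\end{corollary}

\begin{proof}
If $\eps(L;1)<\sqrt[3]{L^3/5}$, then by Theorem \ref{main} the number $\eps(L;1)$ is the
Seshadri constant of $L|_F$ at a very general point of a curve or a surface $F$. For a curve
this is $L\cdot F\geq1$. For a surface it is at least $1$ by the theorem of
\cite{EinLaz93}, which holds for nef and big line bundles (cf.\ \cite{EKL95}), applied on a
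resolution of $F$.
\end{proof}

%*****************************************************************************
\end{document}
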